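\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fU}{\mathfrak{U}}
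\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\hY}{\widehat{Y}}

\title{Completions of Twisted Quantum Loop Algebras\\ and Twisted Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the twisted quantum loop algebra of any affine symmetric pair becomes isomorphic, after completion, to a twisted Yangian. The isomorphism is the restriction of one between the ambient quantum loop algebra and Yangian, it respects coproducts up to a twist, and it yields an equivalence of module categories over $\C[[\hbar]]$.

\medskip\noindent
\emph{Key words:} twisted Yangians; quantum symmetric pairs; completions; Drinfeld twists

\noindent
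\emph{Mathematics Subject Classification:} 17B37; 17B56; 16T20
\end{abstract}

\section{Introduction}

The Yangian and the quantum loop algebra of a simple Lie algebra $\s$ deform the enveloping algebras of $\s[u]$ and $\s[t,t^{-1}]$. The substitution $t=e^u$ identifies completions of these two Lie algebras, and one can ask how much of this survives quantization. Drinfeld \cite{Dr1} stated that the Yangian is an associated graded algebra of the quantum loop algebra. Guay and Ma \cite{GM} gave a proof and also treated the twisted affine types. Gautam and Toledano Laredo \cite{GTL1} showed that, in untwisted type, the completions themselves are isomorphic algebras. They went on to construct equivalences between categories of representations \cite{GTL2,GTL3}.

For the coideal subalgebras that arise in integrable systems with boundary, less is known. Conner and Guay \cite{CG} obtained Olshanski's twisted Yangians \cite{Ol} as associated graded algebras of the twisted quantum loop algebras of Molev, Ragoucy and Sorba \cite{MRS}. Degeneration theorems in current presentations were later proved for split types by Lu, Wang and Zhang \cite{LWZ}, and for the quasi-split types $A_{2n-1}$, $D_n$, $E_6$ by Lu and Zhang \cite{LZ}. Recently Lu \cite{Lu} classified the twisted Yangians of all symmetric pairs as graded coideal subalgebras of Yangians. Three further problems are proposed in the introduction of \cite{CG}: to treat arbitrary symmetric pairs by means of Kolb's coideal subalgebras \cite{Ko}, to lift the degeneration to an isomorphism of completions, and to compare module categories. To our knowledge, the last two have remained open in every type.

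We solve the three problems when the deformation parameter is formal. Theorem~\ref{thmU} states that a quantum loop algebra of any affine type, completed at a finite set of points, is a twist of a completed Yangian. Our main result, Theorem~\ref{thmB}, states that the isomorphism and the twist can be chosen so that a given twisted quantum loop algebra goes to a twisted Yangian. There is no restriction on the Satake diagram, and passing to associated graded algebras gives the degeneration theorem for all symmetric pairs. Corollary~\ref{correp} gives the equivalence of module categories, and shows that every representation which is finitely generated over $\C[[\hbar]]$ comes from a twisted Yangian. Theorem~\ref{thmgl} treats $\gl_N$, $\mathfrak{o}_N$ and $\mathfrak{sp}_N$ in the RTT presentation, and lifts the degeneration isomorphisms of \cite{CG} to the completions.

The proofs proceed order by order in $\hbar$, following Drinfeld's method \cite{Dr2}. Similar methods are used for the uniqueness of Yangians in \cite{GWX} and for quantum symmetric pairs of finite type in \cite{DNTY}. For loop algebras the relevant cohomology does not vanish: there is an infinite-dimensional family of classes coming from changes of the local coordinate. In Section~\ref{secU} we remove these classes by a correction at the previous order. In Section~\ref{secB} we show, by looking at the next order, that the coideal property allows only translations of the coordinate.

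Unlike the homomorphism of \cite{GTL1}, ours is constructed recursively and has no closed formula. We do not treat numerical values of $q$, so an analogue of the analytic equivalence of \cite{GTL2} remains open.

\section{Quantum loop algebras and Yangians of arbitrary type}\label{secU}

Let $\s$ be a complex simple Lie algebra with a diagram automorphism of order $\ell\in\{1,2,3\}$, and let $\cL\subset\s[t,t^{-1}]$ be the corresponding loop algebra. Thus $\cL$ is a derived affine Kac--Moody algebra modulo its centre. It is a Lie algebra over $\cO=\C[z,z^{-1}]$, where $z=t^\ell$, and $\cL\otimes_{\cO}\C[t,t^{-1}]=\s[t,t^{-1}]$. A dot will denote the adjoint action on tensors.

Let $\delta$ be a nonzero multiple of the standard cobracket of $\cL$. Then $\delta(x)=x\cdot r$, where the trigonometric $r$-matrix $r$ is a rational function of $t_1/t_2$ with values in $\s\otimes\s$. It is regular for $t_1^\ell\ne t_2^\ell$, and at $t_1=t_2$ it has a simple pole with invariant residue. We normalize the invariant form of $\s$ so that $r(e^{u-v})-\Omega_{\s}/(u-v)$ is regular at $u=v$, where $\Omega_\s$ is the Casimir tensor.

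\begin{definition}
A \emph{quantum loop algebra} is a topologically free Hopf algebra $\bU$ over $\C[[\hbar]]$ such that $\bU/\hbar\bU=\fU(\cL)$ and $\hbar^{-1}(\Delta-\Delta^{21})$ induces $\delta$.
\end{definition}

The main example is the Drinfeld--Jimbo quantum affine algebra at level zero, with its usual coproduct or the opposite one.

Fix a nonempty finite set $\Sigma\subset\C^\times$. Put $\pi=\prod_{p\in\Sigma}(z-p)$ and $\g=\cL/\pi\cL=\bigoplus_{p\in\Sigma}\s_p$, a sum of copies of $\s$. Let $\Omega$ be the Casimir tensor of $\g$. We filter $\bU$ by the powers $\bK_m=\bK_1^m$ of the kernel $\bK_1$ of $\bU\to\fU(\g)$, and we set $\widehat{\bU}=\varprojlim\bU/\bK_m$.

The substitutions $t=p^{1/\ell}e^u$ give an embedding $\iota$ of $\cL$ into $\fa=\g[[u]]$, which identifies $\cL/\pi^m\cL$ with $\fa/u^m\fa$. We allow $\iota$ to be composed with a $\C[[u]]$-linear automorphism of $\fa$ that is the identity modulo $u$, and we usually omit $\iota$ from the notation. In all cases
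\begin{equation}\label{r}
\delta(x)=x\cdot r,\qquad r\in\frac{\Omega}{u-v}+(\g\otimes\g)[[u,v]].
\end{equation}
Elements of $\C[[u]]^\Sigma$ act on $\fa$ componentwise.

\begin{definition}[\cite{Dr1}]
The \emph{Yangian} $Y=Y(\g)=\bigotimes_pY(\s_p)$ is Drinfeld's graded Hopf algebra, free over $\C[\hbar]$ with $\deg\hbar=1$, such that $Y/\hbar Y=\fU(\g[u])$. It is generated by the primitive elements $x\in\g$ and by $\g$-equivariant lifts $J(x)$ of $xu$ of degree one, and
\[
\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac{\hbar}{2}[x\otimes1,\Omega].
\]
\end{definition}

The cobracket induced by $Y$ is $x\mapsto x\cdot\Omega/(u-v)$. Let $\hY$ and $\cU$ be the completions of $Y$ and $\fU(\g[u])$ with respect to the degree. Then $\hY$ is topologically free over $\C[[\hbar]]$ and $\hY/\hbar\hY=\cU$. Tensor products of such objects are completed in the same way, so that $\fa^{\otimes k}=\g^{\otimes k}[[u_1,\dots,u_k]]$. For $a\in\hbar\C[[\hbar]]^\Sigma$, the translation $\tau_a$, given by $x\mapsto x$ and $J(x)\mapsto J(x)+ax$, is a Hopf automorphism of $\hY$.

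\begin{theorem}\label{thmU}
There exist a $\C[[\hbar]]$-algebra homomorphism $\Phi\colon\bU\to\hY$ which reduces to $\iota$ modulo $\hbar$, and an element $F\in1+\hbar\hY^{\otimes2}$, such that
\begin{gather}
(\Phi\otimes\Phi)\Delta(a)=F\,\Delta(\Phi(a))\,F^{-1}\qquad\text{for all }a\in\bU,\label{inter}\\
(F\otimes1)\,(\Delta\otimes\id)(F)=(1\otimes F)\,(\id\otimes\Delta)(F).\label{twist}
\end{gather}
Any such $\Phi$ satisfies $\Phi^{-1}(\hY_{\ge m})=\bK_m$ and induces an isomorphism of filtered algebras $\widehat{\bU}\to\hY$.
\end{theorem}

The proof uses an observation on filtrations and three cohomology computations.

\begin{lemma}\label{filt}
Let $K_m\subset K'_m$ be two decreasing filtrations of a $\C[[\hbar]]$-module $A$, with $K_0=A$. Suppose that $\hbar K_{m-1}\subset K_m$, that $K'_m\subset K_m+\hbar A$, and that $\hbar a\in K'_m$ implies $a\in K'_{m-1}$. Then $K_m=K'_m$ for all $m$.
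\end{lemma}

\begin{proof}
The hypotheses give $K'_m\subset K_m+\hbar K'_{m-1}$, and we conclude by induction on $m$.
\end{proof}

\begin{lemma}\label{H0}
Let $k\ge1$, let $K$ be the fraction field of $\C[[u_1,\dots,u_k]]$, and let $w\in\g^{\otimes k}\otimes K$. Suppose that $\g$ is spanned by elements $x$ for which there is $e\in\{0,1\}$ with $(xu^{e+2j})\cdot w=0$ for all $j\ge0$. Then $w=0$. In particular, $w=0$ if $w$ is invariant under the dense subalgebra $\cL$ of $\fa$.
\end{lemma}

\begin{proof}
Let $x^{(i)}$ denote the action of $x$ on the $i$th factor. We have $\sum_iu_i^{2j}\,u_i^ex^{(i)}w=0$ for all $j$, so $x^{(i)}w=0$ by the Vandermonde determinant. Since $\g$ has trivial centre, $w=0$.
\end{proof}

\begin{lemma}\label{H1}
Every $1$-cocycle $c\colon\cL\to\fa^{\otimes2}$ has the form $c(x)=x\cdot\rho$, where $\rho\in f(u)\Omega/(u-v)+\fa^{\otimes2}$ for some $f\in\C[[u]]^\Sigma$.
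\end{lemma}

\begin{proof}
Since $\pi^{2m}\cL=[\pi^m\cL,\pi^m\cL]$, the cocycle is continuous and extends to $\fa$. Restrict it to $\g[u]$, rename the variable $w$, and extend scalars to the fraction field $K$ of $\C[[u,v]]$. We obtain a cocycle of $\g\otimes K[w]$ with values in $\g\otimes\g\otimes K$, on which the action is through the evaluations at $w=u$ and $w=v$.

The ideal $N=\g\otimes(w-u)(w-v)K[w]$ acts trivially, and the quotient by it is $\g_K\oplus\g_K$, where $\g_K=\g\otimes K$. Hence $c|_N$ is a module map from $N/[N,N]$, which is the adjoint module of $\g_K\oplus\g_K$, to $\g_K\boxtimes\g_K$. Such a map is zero. So $c$ factors through $\g_K\oplus\g_K$, and Whitehead's lemma gives $c(x)=x\cdot\rho$ with $\rho\in\g\otimes\g\otimes K$.

For $x\in\g$, the tensor $c(xw)-v\,c(x)=(u-v)[x\otimes1,\rho]$ is a power series. Therefore so is $(u-v)\rho$. Its restriction to $u=v$ is $\g$-invariant because $c(x)$ is a power series, so this restriction equals $f(u)\Omega$ for some $f$.
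\end{proof}

\begin{lemma}\label{H2}
$H^2(\cL,\fa)=0$.
\end{lemma}

\begin{proof}
By successive approximation along the submodules $u^j\fa$, it suffices to prove $H^2(\cL,V)=0$ when $\Sigma=\{p\}$ and $V=\cL/\pi\cL$.

The analogous statement holds for $\s[u]$. Indeed, by Garland and Lepowsky \cite{GL}, the Casimir element of $\s$ for the Killing form acts by $d$ on the degree $d$ part of $H_*(u\s[u])$. It acts by $1$ on $V$, and $H_2$ lies in degrees at least two. The Hochschild--Serre spectral sequence and Whitehead's lemmas then give $H^2(\s[u],V)=0$.

Now let $\omega$ be a $2$-cocycle of $\cL$ with values in $V$, and put $I_m=\pi^m\cL$. We use a device familiar from the cohomology of current algebras \cite{NW}. For $x,y\in I_1$ and $w\in\cL$, the cocycle identity reads
\[
w\cdot\omega(x,y)=\omega([w,x],y)+\omega(x,[w,y])+\omega([x,y],w).
\]
It follows that $\omega(\pi x,y)-\omega(x,\pi y)$ is an $\cL$-module map $I_1\otimes I_1\to V$. The coinvariants $(I_1\otimes I_1\otimes V^*)_{\cL}$ form a finitely generated $\cO\otimes\cO$-module. Its fibre at $(p_1,p_2)$ is the space of coinvariants in a tensor product of adjoint evaluation modules at $p_1$, $p_2$ and $p$, and this is zero unless $p_1=p_2=p$. The module is therefore killed by a power of $\pi\otimes1$. Hence there is $k\ge1$ such that $\omega(\pi x,y)=\omega(x,\pi y)$ for $x,y\in I_k$.

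Thus $\omega|_{I_k}$ factors through $\Lambda^2_{\cO}I_k=\pi^{2k}\Lambda^2_{\cO}\cL$, and it vanishes on the boundaries of elements of $\pi^{3k}\Lambda^3_{\cO}\cL$. The sequence $\Lambda^3_{\cO}\cL\to\Lambda^2_{\cO}\cL\to\cL$ is exact, since it becomes exact over $\C[t,t^{-1}]$ by Whitehead's lemma. So $\omega$ vanishes on all cycles in $\pi^{4k}\Lambda^2_\cO\cL$.

Let $E$ be the extension of $\cL$ by $V$ defined by $\omega$, and let $N$ be the derived algebra of the preimage of $I_{2k}$ in $E$. We have just shown that the ideal $N$ meets $V$ trivially. It maps onto $I_{4k}$, so $E$ is the pullback of the extension $E/N$ of $\cL/I_{4k}=\s[u]/u^{4k}\s[u]$. Since $H^2(\s[u],V)=0$, the projection $\s[u]\to\cL/I_{4k}$ lifts to $E/N$. The lift sends $u^{4k}\s[u]$ into $V$, so it kills $u^{8k}\s[u]$. It therefore defines a homomorphism $\cL\to\cL/I_{8k}\to E/N$, which splits $E$.
\end{proof}

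We also need the cobar differential $d\colon\cU^{\otimes k}\to\cU^{\otimes(k+1)}$,
\[
dw=1\otimes w+\sum_{i=1}^k(-1)^i\Delta_i(w)+(-1)^{k+1}w\otimes1,
\]
where $\Delta_i$ is the coproduct of the $i$th factor. The antisymmetrizer satisfies $\Alt\circ\,d=0$, and if $dw=0$, then $\Alt w\in\Lambda^k\fa$ and $w-\Alt w$ is a coboundary \cite[Proposition~2.2]{Dr2}. These facts pass to the completion because $d$ preserves the degree.

\begin{proof}[Proof of Theorem~\ref{thmU}]
Consider pairs $(\Phi,F)$ in which $\Phi$ is only a $\C[[\hbar]]$-linear lift of $\iota\colon\fU(\cL)\to\cU$ with $\Phi(1)=1$, and $F\equiv1$ modulo $\hbar$. Put $\Delta_F=F\Delta(\cdot)F^{-1}$. Suppose that, modulo $\hbar^{n+1}$,
\begin{gather*}
\Phi(a)\Phi(b)-\Phi(ab)\equiv\hbar^n\mu(a,b),\qquad
\Delta_F\Phi(a)-(\Phi\otimes\Phi)\Delta(a)\equiv\hbar^n\eta(a),\\
(F\otimes1)(\Delta\otimes\id)(F)-(1\otimes F)(\id\otimes\Delta)(F)\equiv\hbar^n\alpha,
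\end{gather*}
where $\mu\colon\fU(\cL)^{\otimes2}\to\cU$, $\eta\colon\fU(\cL)\to\cU^{\otimes2}$ and $\alpha\in\cU^{\otimes3}$. For $n=1$ we take $F=1$ and any $\Phi$. We will make $\mu$, $\eta$ and $\alpha$ vanish by changing $F$ by a multiple of $\hbar^n$ and $\Phi$ by a multiple of $\hbar^{\max(1,n-1)}$. The limit of this process is the required pair.

By associativity, $\mu$ is a Hochschild cocycle. So $\omega(x,y)=\mu(x,y)-\mu(y,x)$ is a $2$-cocycle of $\cL$. The pentagon identity for the associator of $\Delta_F$ and the coassociativity of $\bU$ give
\begin{equation}\label{id1}
d\alpha=0,\qquad d\eta(x)=x\cdot\alpha\qquad(x\in\cL).
\end{equation}
Since both coproducts are multiplicative, we have, in Sweedler's notation,
\begin{multline}\label{id2}
\Delta(a)\eta(b)+\eta(a)\Delta(b)-\eta(ab)\\
=\Delta\mu(a,b)-\mu(a_{(1)},b_{(1)})\otimes a_{(2)}b_{(2)}-a_{(1)}b_{(1)}\otimes\mu(a_{(2)},b_{(2)}).
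\end{multline}
In particular,
\begin{equation}\label{id3}
x\cdot\eta(y)-y\cdot\eta(x)-\eta([x,y])=-d\omega(x,y)\qquad(x,y\in\cL).
\end{equation}
Adding $\hbar^n\phi$ to $F$ replaces $\alpha$ by $\alpha-d\phi$ and $\eta(x)$ by $\eta(x)-x\cdot\phi$. Adding $\hbar^n\psi$ to $\Phi$, where $\psi(1)=0$, replaces $\eta(x)$ by $\eta(x)-d\psi(x)$ and adds the Hochschild coboundary of $\psi$ to $\mu$. Here and below, objects defined modulo $\hbar$ are lifted arbitrarily.

We first remove $\alpha$. By \eqref{id1}, $\Alt\alpha$ is an $\cL$-invariant element of $\Lambda^3\fa$, so it is zero by Lemma~\ref{H0}. Hence $\alpha$ is a coboundary, and we may assume $\alpha=0$.

Now each $\eta(x)$ is a cobar cocycle, so $\lambda(x)=\eta(x)-\eta(x)^{21}$ lies in $\Lambda^2\fa$. The right side of \eqref{id3} is a symmetric tensor, so $\lambda$ is a $1$-cocycle. Write $\lambda(x)=x\cdot\rho$, with $\rho$ and $f$ as in Lemma~\ref{H1}. If $n=1$, then $\rho=\Omega/(u-v)-r$, and $f=0$ by \eqref{r}.

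If $n\ge2$, choose $h\in\C[[u]]^\Sigma$ with $h'=-f$. Extend the derivation $\xi=h\partial_u$ of $\fa$ to $\cU$, and add $\hbar^{n-1}\xi\circ\iota$ to $\Phi$. The three defects are still divisible by $\hbar^n$, because $\xi$ is both a derivation and a coderivation and $2n-2\ge n$. Also $\alpha$ is still zero. Since $n\ge2$, the cobracket induced by $\Delta_F$ is $x\mapsto x\cdot r$ on $\cL$, hence on $\fa$. Both $\Delta_F-\Delta_F^{21}$ and $\Delta-\Delta^{21}$ are divisible by $\hbar$, so in the antisymmetrized second defect the term quadratic in $\xi$ has order at least $2n-1>n$. Consequently $\lambda(x)$ changes by
\[
(\xi x)\cdot r-\xi(x\cdot r)=-x\cdot\xi r,
\]
where $\xi$ acts on tensors as $\xi\otimes1+1\otimes\xi$. Modulo $\fa^{\otimes2}$,
\begin{equation}\label{xir}
\xi r\equiv-\frac{h(u)-h(v)}{(u-v)^2}\,\Omega\equiv-h'(u)\frac{\Omega}{u-v}.
\end{equation}
So $f$ is replaced by $f+h'=0$.

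In both cases we now have $\rho\in\fa^{\otimes2}$, and $\rho$ is antisymmetric by Lemma~\ref{H0}. Since $d\rho=0$, adding $\hbar^n\rho/2$ to $F$ makes $\lambda=0$ and keeps $\alpha=0$. Each $\eta(x)$ is then a coboundary, so after changing $\Phi$ we have $\eta|_{\cL}=0$.

By \eqref{id3}, $\omega$ now takes values in the space $\fa$ of primitive elements. By Lemma~\ref{H2}, we can make $\omega=0$ using some $\psi$ with $\psi(\cL)\subset\fa$, and this keeps $\eta|_\cL=0$. Then $x\mapsto(x,0)$ is a Lie homomorphism from $\cL$ to the square-zero extension of $\fU(\cL)$ by $\cU$ defined by $\mu$. It extends to an algebra homomorphism $a\mapsto(a,\psi(a))$, for a new $\psi$ which vanishes on $\C\oplus\cL$. Adding $\hbar^n\psi$ to $\Phi$ makes $\mu=0$. By \eqref{id2}, $\eta$ is now a derivation vanishing on $\cL$, so $\eta=0$. This completes the induction.

It remains to prove the last assertion. We have $\Phi(\bK_1)\subset\hY_{\ge1}$, hence $\bK_m\subset\Phi^{-1}(\hY_{\ge m})$. By the PBW theorem and the equality $[\pi^i\cL,\pi^j\cL]=\pi^{i+j}\cL$, the image of $\bK_m$ in $\fU(\cL)$ is $\iota^{-1}(\cU_{\ge m})$. Lemma~\ref{filt} gives $\bK_m=\Phi^{-1}(\hY_{\ge m})$. Finally, $\bU\to\hY/\hY_{\ge m}$ is surjective, because it is surjective modulo $\hbar$ and $\hbar$ is nilpotent on the target.
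\end{proof}

\section{Twisted quantum loop algebras and twisted Yangians of arbitrary type}\label{secB}

Let $\Theta$ be an involution of $\cL$ of the second kind, so that $\Theta(zx)=\kappa z^{-1}\Theta(x)$ for some $\kappa\in\C^\times$. We let $\Theta$ act on $\cO$ by $z\mapsto\kappa/z$, and we write $p^*=\kappa/p$. A submodule $A$ of a module $A'$ is called \emph{saturated} if $A\cap\hbar A'=\hbar A$.

\begin{definition}\label{defB}
A \emph{twisted quantum loop algebra} is a closed saturated $\C[[\hbar]]$-subalgebra $\bB\subset\bU$ such that $\Delta(\bB)\subset\bU\widehat{\otimes}\bB$ and $\bB/\hbar\bB=\fU(\cL^\Theta)$.
\end{definition}

Every involution of the second kind is conjugate to the one given by an admissible pair (a Satake diagram). For such a pair, Kolb \cite{Ko} defines right coideal subalgebras $B_{\mathbf{c},\mathbf{s}}$ of the quantum affine algebra. He proves that if the parameters are regular at $q=1$ and $c_i(1)=1$, then $B_{\mathbf{c},\mathbf{s}}$ specializes to the enveloping algebra of the fixed subalgebra \cite[Section~10]{Ko}. The involution acts by $-1$ on the centre, so the fixed subalgebra maps isomorphically onto $\cL^\Theta$. Hence, for the opposite coproduct, the $\hbar$-adic form of each of these algebras satisfies Definition~\ref{defB}.

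From now on we assume that $\Sigma^*=\Sigma$. Then $\Theta$ induces an automorphism $\theta$ of $\g$ with $\theta^2=\id$, and it extends to $\fa$ with $\Theta(ux)=-u\Theta(x)$. Put $\Theta_0(xu^k)=\theta(x)(-u)^k$. The automorphism $\Theta_0\Theta$ is $\C[[u]]$-linear and is the identity modulo $u$, and its unipotent square root conjugates $\Theta$ into $\Theta_0$. We choose $\iota$ so that $\Theta=\Theta_0$. Every symmetric pair $(\s,\theta)$ arises in this way, from $\Theta(xt^k)=\theta(x)t^{-k}$ and $\Sigma=\{1\}$.

Let $\g=\g_0\oplus\g_1$ and $\fa=\fk\oplus\fp$ be the decompositions into the eigenspaces for $1$ and $-1$. Then $\cL^\Theta$ is dense in $\fk$, and Lemma~\ref{H0} applies to $\cL^\Theta$-invariant tensors. The centralizer of $\g_0$ in $\g$ is the centre $\fz$ of $\g_0$, and $\fz$ acts faithfully on $\g_1$.

Let $\cV\subset\cU$ be the completion of $\fU(\g[u]^\Theta)$, and let $\cQ=\cU/\cV$. Projecting the last tensor factor to $\cQ$ turns the cobar complex into a complex $\cQ\to\cU\otimes\cQ\to\cU^{\otimes2}\otimes\cQ$, with
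\[
d\psi=1\otimes\psi-\Delta\psi,\qquad d\phi=1\otimes\phi-(\Delta\otimes\id)\phi+(\id\otimes\Delta)\phi.
\]
This is the cobar complex of the left comodule $\cQ$. Symmetrization identifies the coalgebras $\cV\subset\cU$ with the completions of $S\fk\subset S\fk\otimes S\fp$, compatibly with the adjoint action of $\fk$. By the K\"unneth formula, the cobar cohomology of the comodule $\cV$ is $\Lambda^\bullet\fp$, while that of $\cU$ is $\C$, in degree zero. The long exact sequence gives isomorphisms of $\fk$-modules
\begin{equation}\label{HQ}
H^0(\cQ)=\fp,\qquad H^1(\cQ)\cong\Lambda^2\fp.
\end{equation}

We now recall the twisted Yangians of \cite{Ma,BR}. Suppose first that $\Sigma=\{p,p^*\}$, where $p=p^*$ is allowed. The Lie algebra $\fk_+=(u\g[u])^\Theta$ is generated by its lowest component $\fm$, which is $\g_1u$ if $\theta\ne\id$ and $\g u^2$ if $\theta=\id$. There is a homogeneous $\g_0$-equivariant lift $b\colon\fm\to Y$ such that
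\begin{equation}\label{Db}
\Delta b(y)-1\otimes b(y)\in Y\otimes\fU(\g_0)\qquad(y\in\fm).
\end{equation}
If $\theta\ne\id$, take $b(xu)=J(x)+\frac\hbar4[x,C_{\g_0}]$, where $C_{\g_0}$ is the Casimir element of $\g_0$ for the restricted form. With $\Omega_0$ the corresponding tensor,
\begin{equation}\label{Db1}
\Delta b(xu)=b(xu)\otimes1+1\otimes b(xu)+\hbar[x\otimes1,\Omega_0].
\end{equation}
If $\theta=\id$, start with any homogeneous equivariant lift of $xu^2$. The coefficient of $\hbar$ in its reduced coproduct is a cobar cocycle with the same antisymmetrization as $u[x\otimes1,\Omega]$. After an equivariant correction of the lift, these two tensors are equal, and then \eqref{Db} holds for degree reasons.

\begin{definition}
If $\Sigma=\{p,p^*\}$, the \emph{twisted Yangian} $Y^{tw}$ is the $\C[\hbar]$-subalgebra of $Y$ generated by $\g_0$ and $b(\fm)$. For general $\Sigma$, it is the tensor product of these algebras over the orbits $\{p,p^*\}\subset\Sigma$.
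\end{definition}

An orbit with $p\ne p^*$ contributes an ordinary Yangian. Indeed, if we identify $\s_p$ and $\s_{p^*}$ by $\theta$, then the generators above generate $(\id\otimes\nu)\Delta(Y(\s))$, where $\nu$ is the algebra automorphism $x\mapsto x$, $J(x)\mapsto-J(x)$.

For simple $\g$, the next proposition is due to Lu \cite{Lu}, who also shows that every graded coideal quantization of $\g[u]^\Theta$ in $Y$ is isomorphic to $Y^{tw}$. We include a short proof along the same lines.

\begin{proposition}[\cite{Lu}]\label{PBW}
$Y^{tw}$ is a saturated graded left coideal subalgebra of $Y$, and $Y^{tw}/\hbar Y^{tw}=\fU(\g[u]^\Theta)$. For each $\zeta\in\fz[[\hbar]]$ there is a $\C[\hbar]$-algebra homomorphism $\chi_\zeta\colon Y^{tw}\to\C[[\hbar]]$ which equals $(\zeta,\cdot)$ on $\g_0$ and vanishes on the generators $b(y)$.
\end{proposition}

\begin{proof}
We may assume that $\Sigma$ is one orbit. The coideal property follows from \eqref{Db}, and the image of $Y^{tw}$ modulo $\hbar$ is clearly $\fU(\g[u]^\Theta)$.

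The kernel of $T(\fm)\to\fU(\fk_+)$ is generated by a graded $\g_0$-submodule $\mathcal{R}\cong H_2(\fk_+)$. The Casimir element of $\g_0$ for the Killing form of $\g$ acts by $d/2$ on the degree $d$ part of $H_*(\fk_+)$; see \cite{GL,MP}. If $\theta\ne\id$, its eigenvalues are thus at least $1$ on $\mathcal{R}$, whereas they are $1/2$ on $\g_1$ and less than $1$ on $\g_0$. If $\theta=\id$, they are at least $2$ on $\mathcal{R}$ and equal to $1$ on $\g$. In both cases
\begin{equation}\label{Hom}
\Hom_{\g_0}(\mathcal{R},\g\oplus\C)=0.
\end{equation}

Let $A=T(\fm)\rtimes\fU(\g_0)[\hbar]$ and let $\beta\colon A\to Y^{tw}$ be the natural surjection. We show by induction on $d$ that $\beta(\mathcal{R}_d)\subset\hbar Y^{tw}$. If this holds in degrees below $d$, then $Y^{tw}$ is saturated in those degrees. So the left coideal $W=\C[\hbar]Y^{tw}_{<d}$ is a graded direct summand of $Y$. For $\rho\in\mathcal{R}_d$, write $\beta(\rho)=\hbar y_\rho$. By \eqref{Db}, the class of $y_\rho$ in $Y/W$ satisfies $\Delta y=1\otimes y$. Filter the solutions of this equation of degree $d-1$ by divisibility by $\hbar$. By \eqref{HQ}, the successive quotients embed in $\fp$. So \eqref{Hom} forces $y_\rho\in W$, as required.

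It follows that $Y^{tw}$ is saturated, and that $\ker\beta$ is generated by elements $\rho-\hbar a_\rho$ with $\rho\in\mathcal{R}$. We may choose $a_\rho\in A$ to depend equivariantly on $\rho$. By \eqref{Hom}, these generators lie in $[\g_0,A]$. So every character of $A$, and in particular $\chi_\zeta$, descends to $Y^{tw}$.
\end{proof}

Let $\hY^{tw}$ be the completion of $Y^{tw}$, and set
\[
j_\zeta=(\id\otimes\chi_\zeta)\Delta\colon\hY^{tw}\to\hY,\qquad C_\zeta=j_\zeta(\hY^{tw}).
\]
The homomorphism $j_\zeta$ respects the filtrations by degree, satisfies $\Delta j_\zeta=(\id\otimes j_\zeta)\Delta$, and reduces modulo $\hbar$ to a graded automorphism of $\cV$. Hence it is a filtered isomorphism onto $C_\zeta$, and $C_\zeta$ is a left coideal subalgebra and a topological direct summand of $\hY$, with reduction $\cV$. By \eqref{Db1}, topological generators of $C_\zeta$ are obtained from those of $\hY^{tw}$ by replacing $b(xu)$ with $b(xu)+\hbar[x,\zeta]$. If $\g_0$ is semisimple, then $\zeta=0$ and $j_\zeta$ is the inclusion.

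We filter $\bB$ by $\bB_m=\bB\cap\bK_m$, and denote its completion by $\widehat{\bB}\subset\widehat{\bU}$.

\begin{theorem}\label{thmB}
Let $\bB\subset\bU$ be a twisted quantum loop algebra. The pair $(\Phi,F)$ of Theorem~{\rm\ref{thmU}} can be chosen so that, for some $\zeta\in\fz[[\hbar]]$,
\[
\Phi(\widehat{\bB})=C_\zeta\qquad\text{and}\qquad F\in\hY\otimes C_\zeta.
\]
In particular, $\Phi^{tw}=j_\zeta^{-1}\Phi$ is an isomorphism of filtered algebras $\widehat{\bB}\to\hY^{tw}$, and $\gr\bB\cong Y^{tw}$.
\end{theorem}

\begin{lemma}\label{H1tw}
Every $1$-cocycle $c\colon\cL^\Theta\to\fp$ can be written uniquely as $c(x)=h\,\partial_ux+[x,y]$, where $y\in u^{-1}\fz+\fp$ and $h\in\C[[u]]^\Sigma$ satisfies $h_{p^*}(u)=h_p(-u)$.
\end{lemma}

\begin{proof}
Let $\varpi=\pi\Theta(\pi)$. For $x,x'\in\cL^\Theta$, applying $c$ to $[x,\varpi^{2m}x']=[\varpi^mx,\varpi^mx']$ shows that $[x,c(\varpi^{2m}x')]\in u^{2m}\fa$. Since $\fk\supset\g_0+u\g_1$, we get $c(\varpi^{2m}x')\in u^{2m-1}\fa$. So $c$ is continuous and extends to $\fk$.

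As in Lemma~\ref{H1}, we obtain a $K$-linear cocycle from $\fk_K=\g[w]^\Theta\otimes K$ to $\g_K$, where now $K=\C((u))$. The evaluation $w=u$ maps $\fk_K$ onto $\g_K$, with kernel $N=(w^2-u^2)\fk_K$. The restriction $c|_N$ is a module map. It kills $(w^2-u^2)N$, because $[\fk_K,(w^2-u^2)N]=[N,N]$ and $\g_K$ has trivial centre. It thus induces an endomorphism of the adjoint module $N/(w^2-u^2)N\cong\g_K$, which is a scalar on each $\s_p$. The cocycle $\partial_u$ induces the scalar $2u$. So there is a unique $h\in K^\Sigma$ for which $c-h\partial_u$ factors through $\g_K$. By Whitehead's lemma, $c(x)=h\,\partial_ux+[x,y]$ for a unique $y\in\g((u))$. As $\Theta c=-c$, uniqueness gives $h_{p^*}(u)=h_p(-u)$ and $\Theta y=-y$.

It remains to bound the poles. For $x\in\g_0$ we have $c(xu^2)-u^2c(x)=2uhx$, so the poles of $h$ are at most simple. We also have $c(x)=[x,y]$, so the polar coefficients of $y$ lie in $\fz$. Since $\Theta y=-y$, only odd powers of $u$ occur in the polar part of $y$. For $x\in\g_1$ we have $c(xu)=hx+u[x,y]$. The polar part of the first term involves only $u^{-1}$ and that of the second involves only even powers, so both terms are regular. Hence $y\in u^{-1}\fz+\fp$, and $h_p$ is regular if $p\ne p^*$. If $p=p^*$, then $h_p$ is even, so it is regular too.
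\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The set of pairs $(\Phi,F)$ as in Theorem~\ref{thmU} is stable under the translations $\tau_a$ and under the gauge transformations
\[
(\Phi,F)\longmapsto\big(g\Phi(\cdot)g^{-1},\ (g\otimes g)F\Delta(g)^{-1}\big),\qquad g\in1+\hbar\hY.
\]
Let $\pr\colon\hY\to\hY/C_\zeta$ be the projection. Suppose that, modulo $\hbar^{n+1}$,
\[
\pr\Phi|_{\bB}\equiv\hbar^nc,\qquad(\id\otimes\pr)F\equiv\hbar^n\phi,
\]
where $c\colon\fU(\cL^\Theta)\to\cQ$ and $\phi\in\cU\otimes\cQ$. This holds for $n=1$, with $\zeta=0$ and any pair $(\Phi,F)$. The map $c$ is a derivation, so it is determined by its restriction to $\cL^\Theta$, which is a $1$-cocycle. We will make $c$ and $\phi$ vanish while changing $\Phi$, $F$ and $\hbar\zeta$ only by multiples of $\hbar^n$.

We first remove $\phi$. Apply $\pr$ to the last factor of \eqref{twist}, and to the last factor of \eqref{inter} for a lift $a\in\bB$ of $x\in\cL^\Theta$. Since $C_\zeta$ and $\bB$ are left coideal subalgebras, the coefficients of $\hbar^n$ give
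\begin{equation}\label{dc}
d\phi=0,\qquad dc(x)=-x\cdot\phi.
\end{equation}
So the class of $\phi$ in $H^1(\cQ)\cong\Lambda^2\fp$ is invariant, and it vanishes by Lemma~\ref{H0}. The gauge transformation by $1+\hbar^n\psi$ replaces $\phi$ by $\phi+d\psi$ and $c(x)$ by $c(x)-[x,\psi]$. We may therefore assume that $\phi=0$. Then $c(\cL^\Theta)\subset\fp$, by \eqref{dc} and \eqref{HQ}. By Lemma~\ref{H1tw}, $c$ is the restriction to $\cL^\Theta$ of the derivation
\[
\xi=h\partial_u+[\,\cdot\,,y]
\]
of $\g((u))$, and $\xi$ anticommutes with $\Theta$.

Next we show that $h$ is constant. With $a$ and $x$ as above, subtract from \eqref{inter} its flip, apply $\pr\otimes\pr$, and compute modulo $\hbar^{n+2}$. Let $\Pi=\frac14(1-\Theta)\otimes(1-\Theta)$.

On the left side, $\hbar^{-1}(\Delta-\Delta^{21})(a)$ lies in the direct summand $\bU\widehat{\otimes}\bB+\bB\widehat{\otimes}\bU$ and reduces to $\delta(x)$. The left side is therefore
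\[
\hbar^{n+1}(\pr\otimes\,c+c\otimes\pr)\,\delta(x)=\hbar^{n+1}\,\Pi\,\xi(x\cdot r).
\]
For the right side, write $F=F_0+\hbar^{n+1}F_1$ and $\Phi(a)=a_0+\hbar^na_1$, where $F_0\in\hY\otimes C_\zeta$, $a_0\in C_\zeta$, and $a_1$ reduces to $\xi x$. The element $F_0\Delta(a_0)F_0^{-1}$ and its flip are killed by $\pr\otimes\pr$. Since $\Delta_F$ induces the cobracket \eqref{r}, the right side is
\[
\hbar^{n+1}\big(\Pi((\xi x)\cdot r)-x\cdot w\big),
\]
where $w\in\cQ\otimes\cQ$ is the image of $F_1-F_1^{21}$ and does not depend on $x$. The $\fk$-module $\fp$ is a direct summand of $\cQ$, by symmetrization. Let $w_0$ be the component of $w$ in $\fp\otimes\fp$. Comparing the two sides gives
\[
x\cdot(\Pi\,\xi r+w_0)=0\qquad\text{for all }x\in\cL^\Theta.
\]
By Lemma~\ref{H0}, $\Pi\,\xi r=-w_0$ is a power series.

On the other hand, \eqref{xir} and the invariance of $\Omega$ show that $\xi r$ equals $-h'(u)\Omega/(u-v)$ up to terms with poles only along $uv=0$. The tensor $h'(u)\Omega/(u-v)$ is fixed by $\Theta\otimes\Theta$, because $h_{p^*}(u)=h_p(-u)$. The operators $\Theta\otimes1$ and $1\otimes\Theta$ move its pole to $u=-v$. So the residue of $\Pi\,\xi r$ along $u=v$ is $-\frac12h'\Omega$, and we conclude that $h'=0$.

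We can now remove $c$. Write $y=\zeta_0u^{-1}+y_0$ with $\zeta_0\in\fz$ and $y_0\in\fp$. The translation $\tau_{-\hbar^nh}$ subtracts $h\partial_u$ from $c$, and it does not change $F$ modulo $\hbar^{n+1}$. The gauge transformation by $1+\hbar^ny_0$ subtracts $[\,\cdot\,,y_0]$ from $c$, and it keeps $\phi=0$ because $dy_0=0$. We are left with $c(x)=[x,\zeta_0u^{-1}]$.

Put $\zeta'=\zeta+\hbar^{n-1}\zeta_0$, and let $\pr'$ be the projection modulo $C_{\zeta'}$. The generators of $C_\zeta$ and $C_{\zeta'}$ agree modulo $\hbar^n$, so $\hbar^{-n}\pr'|_{C_\zeta}$ induces a continuous derivation $\cV\to\cQ$. It sends $xu$ to $-[x,\zeta_0]$ for $x\in\g_1$, and it kills the other generators. Hence it equals $-c$ on $\cL^\Theta$, and replacing $\zeta$ by $\zeta'$ makes $c=0$. We still have $\phi=0$, because $F-1$ lies in $\hbar\,\hY\otimes C_\zeta$ modulo $\hbar^{n+1}$. This completes the induction.

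In the limit we obtain $\Phi(\bB)\subset C_\zeta$ and $F\in\hY\otimes C_\zeta$. The map $\bB/\bB_m\to C_\zeta/(C_\zeta\cap\hY_{\ge m})$ is injective by Theorem~\ref{thmU}. It is surjective because it is surjective modulo $\hbar$. Hence $\Phi(\widehat{\bB})=C_\zeta$.
\end{proof}

Call a module $M$ over a filtered $\C[[\hbar]]$-algebra \emph{continuous} if it is finitely generated over $\C[[\hbar]]$ and each $M/\hbar^nM$ is killed by some term of the filtration. For $\bU$ and $\bB$, this notion depends on $\Sigma$.

\begin{corollary}\label{correp}
\begin{enumerate}
\item[\rm(a)] Pullback along $\Phi$ is a monoidal equivalence from continuous $\hY$-modules to continuous $\bU$-modules. Pullback along $\Phi^{tw}$ is an equivalence from continuous $\hY^{tw}$-modules to continuous $\bB$-modules, and it is compatible with the actions of these two monoidal categories.
\item[\rm(b)] Every $\bB$-module which is finitely generated over $\C[[\hbar]]$ is continuous for some $\Sigma$.
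\item[\rm(c)] There is an exact functor $V\mapsto V((\hbar))$ from finite-dimensional $Y^{tw}/(\hbar-1)$-modules to $\bB[\hbar^{-1}]$-modules. It sends non-isomorphic simple modules to non-isomorphic absolutely simple modules.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Continuous modules extend uniquely to the completions, so both functors are equivalences. By \eqref{twist}, we may multiply $F$ by a scalar so that $(\varepsilon\otimes\id)F=(\id\otimes\varepsilon)F=1$. The compatibility isomorphisms are given by the actions of $F$ and $(\id\otimes j_\zeta^{-1})F$. They are module maps by \eqref{inter}, and they are coherent by \eqref{twist}.

(b) Let $M$ be such a module. The Lie algebra $\cL^\Theta$ is a finitely generated $\cO^\Theta$-module and becomes simple over the fraction field. The annihilator $\fn$ of $M/\hbar M$ in $\cL^\Theta$ is nonzero. So $[\cL^\Theta,\fn]$ is a nonzero $\cO^\Theta$-stable ideal, and $\fn\supset f\cL^\Theta$ for some nonzero $f\in\cO^\Theta$. Let $\Sigma$ consist of the zeros of $f$ and the points $\pm\sqrt\kappa$, and put $\fn_m=\cL^\Theta\cap\pi^m\cL$.

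We have $\fn_1=[\cL^\Theta,\fn_1]$, and $\fn_{2m-1}$ lies in the $m$th term of the lower central series of $\fn_1$. Indeed, these are statements about finitely generated $\cO^\Theta$-modules, so they can be checked after completing at each point. Above $\Sigma$ they hold because $\fk_+$ is generated by $\fm=[\g_0,\fm]$, in degree at most two. At the other points the completion is the perfect Lie algebra $\s[[u]]$.

The image of $\fn_1$ in $\End(M/\hbar M)$ is thus a nilpotent ideal contained in the derived algebra of the image of $\cL^\Theta$. It therefore acts nilpotently, and $\bB_1^kM\subset\hbar M$ for some $k$. By the PBW theorem, $\bB_{2m}\subset\bB_1^m+\hbar\bB$. By Theorem~\ref{thmU}, this improves to $\bB_{2m}\subset\bB_1^m+\hbar\bB_{m-1}$. Hence if $\bB_{m-1}M\subset\hbar^{n-1}M$ and $m\ge kn$, then $\bB_{2m}M\subset\hbar^nM$. Continuity follows by induction on $n$.

(c) Let an element $y\in Y^{tw}$ of degree $d$ act on $V[[\hbar]]$ as $\hbar^d$ times its action on $V$. This defines a continuous $\hY^{tw}$-module, hence a $\bB$-module. The images of $\bB$ and $\hY^{tw}$ in $\End(V)[[\hbar]]$ coincide, since $\C[[\hbar]]$-submodules of the latter are closed. So the image of $\bB[\hbar^{-1}]$ is obtained from the image of $Y^{tw}$ in $\End(V)$ by extending scalars. The assertions follow by applying this to simple modules and to their direct sums.
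\end{proof}

\section{The RTT presentations for $\gl_N$, $\mathfrak{o}_N$ and $\mathfrak{sp}_N$}\label{secgl}

The algebras of \cite{CG} are built on $\gl_N$, so their centres need separate treatment. Let $N\ge2$ and $q=e^{\hbar/2}$, and put
\[
R_q(w,z)=\sum_{i,j}\big(wq^{-\delta_{ij}}-zq^{\delta_{ij}}\big)E_{ii}\otimes E_{jj}-(q-q^{-1})\Big(w\sum_{i>j}E_{ij}\otimes E_{ji}+z\sum_{i<j}E_{ij}\otimes E_{ji}\Big).
\]
The quantum loop algebra of $\gl_N$ is generated by the coefficients of matrices $T(w)=\sum_{k\ge0}T^{(k)}w^{-k}$ and $\overline{T}(w)=\sum_{k\ge0}\overline{T}^{(k)}w^k$. Here $T^{(0)}$ is lower triangular, $\overline{T}^{(0)}$ is upper triangular, and their diagonals are mutually inverse. The other relations are $R_q(w,z)A_1(w)A'_2(z)=A'_2(z)A_1(w)R_q(w,z)$ for $(A,A')=(T,T)$, $(\overline{T},\overline{T})$, $(\overline{T},T)$.

Let $\bU_N$ be the $\hbar$-adic completion of the form generated by the coefficients of $(T(w)-1)/\hbar$ and $(\overline{T}(w)-1)/\hbar$, with the matrix coproduct. For $f=\sum f_kz^k\in\C[z,z^{-1}]$, set
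\begin{equation}\label{Tf}
T[f]=\frac1{q-q^{-1}}\Big(\sum_{k\ge0}f_kT^{(k)}-\sum_{k\ge0}f_{-k}\overline{T}^{(k)}\Big).
\end{equation}

Let $\g_N$ be $\mathfrak{o}_N$ or $\mathfrak{sp}_N$. Put $G_q=1$ in the first case and $G_q=\sum_k(qE_{2k-1,2k}-E_{2k,2k-1})$ in the second, and let $G$ be the value of $G_q$ at $q=1$. Let $\bB_N\subset\bU_N$ be the closed subalgebra generated by the coefficients of $(S(w)-G_q)/\hbar$, where $S(w)=T(w)G_q\overline{T}(w^{-1})^\top$.

We use the following facts from \cite[Section~3]{MRS}. The reduction of $\bU_N$ modulo $\hbar$ is $\fU(\gl_N[z,z^{-1}])$, and $T_{ij}[f]$ lifts $E_{ij}f$. The subalgebra $\bB_N$ is a saturated left coideal with reduction $\fU(\gl_N[z,z^{-1}]^\Theta)$, where $\Theta(Xz^k)=-GX^\top G^{-1}z^{-k}$.

The Yangian $Y(\gl_N)$ is generated by the entries of the matrices $\mathsf{t}^{(m+1)}$, which have degree $m\ge0$. The series $\mathsf{t}(x)=1+\hbar\sum_{k\ge1}\mathsf{t}^{(k)}x^{-k}$ satisfies the RTT relation for $R(x)=1-\hbar P/x$, where $P$ is the flip. Olshanski's twisted Yangian $Y^{tw}(\g_N)$ is the subalgebra generated by the entries of the matrices $\mathsf{s}^{(k)}$ defined by $\mathsf{t}(x)G\,\mathsf{t}(-x)^\top=G+\hbar\sum_{k\ge1}\mathsf{s}^{(k)}x^{-k}$.

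Let $(\bK_m)$ be the smallest decreasing multiplicative filtration such that $\bK_0=\bU_N$, $\hbar\in\bK_1$, and $T_{ij}[f]\in\bK_m$ whenever $(z-1)^m$ divides $f$. We give $\bB_N$ the induced filtration.

\begin{remark}
Our filtrations differ slightly from those of \cite{CG}. There the twisted filtration is defined intrinsically, and the two generators $(T_{ii}^{(0)}-1)/(q-1)$ and $(\overline{T}_{ii}^{(0)}-1)/(q-1)$ are used in place of $T_{ii}[1]$. Their sum vanishes at $q=1$ and is consequently placed in every $\bK_m$, whereas its class in degree one has to be $\frac\hbar2(\mathsf{t}_{ii}^{(1)})^2\ne0$. For this reason we rederive the degeneration map of \cite{CG} for our filtration in Lemma~\ref{deg}.
\end{remark}

\begin{theorem}\label{thmgl}
There is an isomorphism of filtered algebras $\Phi_N\colon\widehat{\bU}_N\to\hY(\gl_N)$ such that
\[
\Phi_N\big(T_{ij}[(z-1)^m]\big)\in\mathsf{t}_{ij}^{(m+1)}+\hY(\gl_N)_{\ge m+1}\qquad\text{and}\qquad\Phi_N(\widehat{\bB}_N)=\hY^{tw}(\g_N).
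\]
It satisfies \eqref{inter} and \eqref{twist} for some $F\in1+\hbar\,\hY(\gl_N)\otimes\hY^{tw}(\g_N)$.
\end{theorem}

For $n\ge0$, define $\rho_n\colon\bU_N\to\End(\C^N)^{\otimes n}[[x_1,\dots,x_n,\hbar]]$ by sending $T(w)$ and $\overline{T}(w)$ to the expansions at $\infty$ and $0$ of
\[
\mathbf{R}(w)=\prod_{a=1}^n\frac{R_q(w,e^{x_a})_{0a}}{w-e^{x_a}}.
\]
The \emph{order} of a power series will mean its lowest total degree in $\hbar$ and the other variables.

\begin{lemma}\label{deg}
The ideal $\bK_m$ consists of the elements whose images under all the $\rho_n$ have order at least $m$. There is an isomorphism of graded Hopf algebras $\varphi\colon Y(\gl_N)\to\gr\bU_N$ which sends $\mathsf{t}_{ij}^{(m+1)}$ to the class of $T_{ij}[(z-1)^m]$, and $\varphi(Y^{tw}(\g_N))\subset\gr\bB_N$.
\end{lemma}

\begin{proof}
Define $\rho'_n$ on $Y(\gl_N)$ by $\mathsf{t}(x)\mapsto\prod_aR(x-x_a)_{0a}$. Modulo $\hbar$, the common kernel of the $\rho'_n$ is a bi-ideal of $\fU(\gl_N[u])$ containing no nonzero primitive element, so it is zero. Hence the $\rho_n'$ are jointly faithful on $Y(\gl_N)$ as well.

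By the residue theorem, $(q-q^{-1})\rho_n(T[f])$ is the sum of the residues of $f(e^x)\mathbf{R}(e^x)\,dx$ at $x=x_1,\dots,x_n$. The operation which sends a power series $g$ to the sum of the residues of $g\,dx/\prod_a(x-x_a)$ is homogeneous of degree $1-n$. Moreover $R_q(e^x,e^{x_a})=x-x_a-\hbar P$ up to terms of order two. Therefore, if $f=(z-1)^mf_1$, then
\[
\rho_n(T[f])=f_1(1)\,\rho'_n(\mathsf{t}^{(m+1)})+\text{terms of order greater than }m.
\]
So $\bK_m$ is contained in the set described in the statement. The two have the same image modulo $\hbar$, by the faithfulness just proved, and Lemma~\ref{filt} shows that they are equal.

Taking lowest terms now embeds $\gr\bU_N$ in $\prod_n\End(\C^N)^{\otimes n}[x_1,\dots,x_n,\hbar]$, with the same image as $Y(\gl_N)$. This defines $\varphi$. The identities $(\rho_n\otimes\rho_{k})\Delta=\rho_{n+k}$ and $(\rho'_n\otimes\rho'_k)\Delta=\rho'_{n+k}$ show that $\Delta$ respects the filtration and that $\varphi$ respects coproducts.

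Finally, let $f=z(z-1)^m$. The same residue computation, with poles at $x=\pm x_a$, shows that the entries of $(q-q^{-1})^{-1}\sum_kf_kS^{(k)}$ lie in $\bK_m$ and have classes $\varphi(\mathsf{s}_{ij}^{(m+1)})$. Here $S^{(k)}$ is the coefficient of $w^{-k}$ in $S(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmgl}]
We first split off the centre. Let $D(w)$ and $\overline{D}(w)$ be the quantum determinants of $T$ and $\overline{T}$, normalized so that their factors have the arguments $q^{N-1}w,q^{N-3}w,\dots,q^{1-N}w$. They are central, group-like and congruent to $1$ modulo $\hbar$, and their constant terms are mutually inverse. Define series $\gamma,\overline{\gamma}\equiv1$ by $\prod_{j=0}^{N-1}\gamma(q^{N-1-2j}w)=D(w)$ and the analogous formula for $\overline{D}$. Define $Z[f]$ by \eqref{Tf}, with $\log\gamma$ and $\log\overline{\gamma}$ in place of $T$ and $\overline{T}$. Then $Z[f]$ is central and primitive, and it lifts the scalar matrix $f/N$.

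Under $\rho_1$, both determinants act by expansions of $q^{-1}(w-q^{e+2}e^{x_1})/(w-q^{e}e^{x_1})$ for some integer exponent $e$ of $q$. Taking logarithms, we find
\[
\rho_1(Z[f])=\frac{\hbar}{q-q^{-1}}\,\sigma(\hbar\partial_{x_1})f(e^{x_1})
\]
for a power series $\sigma$ which does not depend on $f$. Since $Z[f]$ is primitive, Lemma~\ref{deg} shows that $Z[f]\in\bK_m$ whenever $(z-1)^m$ divides $f$.

The assignment $T\mapsto\gamma^{-1}T$, $\overline{T}\mapsto\overline{\gamma}^{-1}\overline{T}$ defines an idempotent Hopf endomorphism $\epsilon$ of $\bU_N$. Its image $\bU'$ quantizes $\mathfrak{sl}_N[z,z^{-1}]$ with the standard cobracket, up to a scalar \cite{DF}. Let $\mathcal{Z}$ be the $\hbar$-adically completed polynomial algebra on the $Z[z^k]$. Multiplication $\mathcal{Z}\widehat{\otimes}\bU'\to\bU_N$ is an isomorphism of Hopf algebras, because it is bijective modulo $\hbar$.

By \cite[Section~4.1]{MRS}, the Sklyanin determinant of $S(q^{N-1}w)$ equals $D(w)\overline{D}(w^{-1})$ times a nonzero scalar rational function. Since $\bB_N$ is saturated, it contains the coefficients of $\hbar^{-1}\log\big(D(w)\overline{D}(w^{-1})\big)$. Up to units of $\C[[\hbar]]$, these are the elements $Z[z^k-z^{-k}]$, and so are the coefficients of $\hbar^{-1}\log\big(\gamma(w)\overline{\gamma}(w^{-1})\big)$. Hence $\epsilon(\bB_N)\subset\bB_N$, and $\bB'=\epsilon(\bB_N)=\bB_N\cap\bU'$ is a twisted quantum loop algebra in $\bU'$. Comparing reductions modulo $\hbar$ gives $\bB_N=\mathcal{Z}^{tw}\widehat{\otimes}\bB'$, where $\mathcal{Z}^{tw}$ is topologically generated by the $Z[z^k-z^{-k}]$.

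Apply Theorem~\ref{thmB} to $\bB'\subset\bU'$ with $\Sigma=\{1\}$. We can take $\zeta=0$. This is automatic unless $\g_N=\mathfrak{o}_2$, since otherwise $\fz=0$. For $\mathfrak{o}_2$, conjugation by $\operatorname{diag}(1,-1)$ is an involution of all the data, and it acts on $\fz$ by $-1$. Every choice in the proofs of Theorems~\ref{thmU} and~\ref{thmB} is a lift or a solution of a system of linear equations, so by averaging it can be made equivariantly. Then $\zeta$ is invariant, hence zero.

Let $H=\C[c_0,c_1,\dots]\otimes Y(\mathfrak{sl}_N)$, where $c_m$ is primitive of degree $m$, and let $H^{tw}=\C[c_1,c_3,\dots]\otimes Y^{tw}$. Extend $\Phi$ to $\Psi\colon\bU_N\to\widehat{H}$ by sending $Z[f]$ to $\sum_ma_mc_m$, where $f(e^u)=\sum_ma_mu^m$. Then $(\Psi,F)$ satisfies \eqref{inter} and \eqref{twist}.

Consider the smallest multiplicative filtration of $\bU_N$ which has the kernel of $\bU'\to\fU(\mathfrak{sl}_N)$ in degree one, and $Z[f]$ in degree $m$ whenever $(z-1)^m$ divides $f$. It is contained in each of the filtrations $\bK_m$ and $\Psi^{-1}(\widehat{H}_{\ge m})$, and all three have the same image modulo $\hbar$. By Lemma~\ref{filt}, they coincide. As at the end of the proofs of Theorems~\ref{thmU} and~\ref{thmB}, $\Psi$ induces filtered isomorphisms $\widehat{\bU}_N\to\widehat{H}$ and $\widehat{\bB}_N\to\widehat{H}^{tw}$.

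In particular $\gr\bB_N$ is saturated in $\gr\bU_N$, because $H^{tw}$ is saturated in $H$. It contains $\varphi(Y^{tw}(\g_N))$, and both have the image $\fU(\gl_N[u]^\Theta)$ modulo $\hbar$. So they are equal, by induction on the degree. Finally, $\gr\Psi$ is a Hopf isomorphism, because $F\equiv1$ modulo $\hbar$. The map $\Phi_N=\varphi^{-1}\circ(\gr\Psi)^{-1}\circ\Psi$ and the corresponding image of $F$ have all the stated properties.
\end{proof}

\end{document}
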